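\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\fh}{\mathfrak{h}}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defin}[prop]{Definition}

\title{Gaussian fluctuations of the density field\\ of the ASEP with deterministic initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \sloppy

\begin{abstract}
We consider the asymmetric simple exclusion process on the Euler scale, started from a deterministic configuration with an arbitrary macroscopic density profile.

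We prove that the density field fluctuates on the scale $N^{1/6}$ and has a Gaussian limit, jointly at finitely many times, both before and after the formation of shocks. The covariance is expressed through the KPZ fixed point with parabolic initial data. In particular, the area of the corner growth model is asymptotically normal with variance of order $t^{7/3}$.
\end{abstract}

\section{Introduction}
We study the central limit theorem that accompanies the hydrodynamic limit of the ASEP (asymmetric simple exclusion process). We treat the case where all the randomness comes from the dynamics.

Particles on $\Z$ jump to the right with rate $p$ and to the left with rate $q<p$, and jumps onto occupied sites are suppressed. Let $\eta_t(x)\in\{0,1\}$ be the occupation variables. If space and time are both scaled by $N$, the density converges to the entropy solution of the Burgers equation~\cite{Re91}. The fluctuations around this law of large numbers are recorded by the density field
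\begin{equation}\label{eqField}
\sum_{x\in\Z}\varphi(x/N)\big(\eta_{Nt}(x)-\E\,\eta_{Nt}(x)\big),
\end{equation}
where $\varphi$ is a test function.

For product initial measures, (\ref{eqField}) is of order $N^{1/2}$. On this scale one sees only the initial randomness, carried along the characteristics. For deterministic initial conditions that limit is zero, and the question is to find the true order and the limit law.

Our main result, Theorem~\ref{ThmMain}, answers this question. The order is $N^{1/6}$, and the limit at a given time is the derivative of a white noise in space. The intensity of this noise depends on the local density and on the rate at which the characteristics spread. No regularity of the profile is assumed, so shocks, rarefaction fans and empty regions are all allowed.

The exponent has a simple origin. By summation by parts, (\ref{eqField}) is a macroscopic average of the height function. According to the Kardar-Parisi-Zhang (KPZ) scaling, the height has fluctuations of order $N^{1/3}$ and correlation length $N^{2/3}$. One therefore averages about $N^{1/3}$ weakly dependent terms of size $N^{1/3}$.

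The local KPZ limit is known, but it says nothing about distances much larger than $N^{2/3}$. The main work is thus a summable bound on the covariance of the heights, valid up to macroscopic distances (Theorem~\ref{ThmCov}). To obtain it, we show that two distant heights are, with high probability, functions of disjoint sets of clocks except during a short initial period. The irregularity of the profile enters only through small powers of a Hardy--Littlewood maximal function, and these are integrable.

\vspace{0.5em}
\emph{Previous results.} The transport of initial fluctuations on the scale $N^{1/2}$ was proved in~\cite{FF94} in equilibrium, and in~\cite{Re02,Se02} for totally asymmetric dynamics out of equilibrium. The problem of describing the fluctuations below that scale is discussed in~\cite{Se05}, where it is solved for independent walks.

For the ASEP, the Tracy--Widom limit of the height at one point goes back to~\cite{Jo00,TW09}. The full limit in a window of size $N^{2/3}$ was obtained in~\cite{MQR21,QS23,ACH24a,ACH24b}.

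Central limit theorems for spatial averages are known for the continuum objects: for the Airy$_1$ and Airy$_2$ processes~\cite{Pu23}, for the flat KPZ fixed point at several times~\cite{CP26}, and for the narrow wedge KPZ equation~\cite{GP25}. These are the results closest to ours. The first two take the KPZ limit before averaging, and all three rely on spatial stationarity. As in~\cite{Pu23}, we use association and Newman's method~\cite{Ne80}. Covariances of Airy processes were bounded by localizing geodesics in~\cite{BBF23}.

The variance of the volume in corner growth was studied heuristically and numerically in~\cite{OK13}. To our knowledge, the order and the law of (\ref{eqField}) had not been established even for $q=0$ and the step initial condition.

\vspace{0.5em}
\emph{Outline.} Section~\ref{SectModel} contains the model, the main theorem, and its specializations to flat and step initial conditions. The limit processes are defined in Section~\ref{SectLimit}. Section~\ref{SectFinite} collects estimates at finite time. The covariance bound is proved in Section~\ref{SectCov} and the central limit theorem in Section~\ref{SectAsympt}.

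\section{The ASEP and limit results}\label{SectModel}
\subsection{The ASEP}
We fix $p>q\geq0$ and choose the time unit so that $p-q=1$. A \emph{height function} is a map $h:\Z\to\Z$ with increments $\pm1$. It encodes a configuration through $h(x)-h(x-1)=1-2\eta(x)$.

Every site $x$ carries two Poisson clocks on the time axis $\R$, with rates $p$ and $q$, and all clocks are independent. When they ring, $h(x)$ is replaced by
\begin{equation}\label{eqUpdate}
\min\{h(x-1),h(x+1)\}+1\quad\textrm{and}\quad\max\{h(x-1),h(x+1)\}-1,
\end{equation}
respectively. This is the ASEP. Unless stated otherwise, different initial conditions are evolved with the same clocks. The rules (\ref{eqUpdate}) preserve the order of height functions and of particle configurations, and they are symmetric under $x\mapsto-x$.

We write $h(x,t)$ for the height at time $t$. We write $H(y,s;x,t)$ for the height at $(x,t)$ of the process started at time $s$ from the wedge $|\cdot-y|$. Real positions are rounded down. By monotonicity, for space-time points $a,b,b'$ in chronological order,
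\begin{equation}\label{eqSub}
h(b)\leq h(a)+H(a;b),\qquad H(a;b')\leq H(a;b)+H(b;b').
\end{equation}

Heights increase if a ring of the first type is added and decrease if a ring of the second type is added. By the Harris inequality~\cite[Theorem 20.4]{LP17}, for a deterministic initial condition the variables $h(x,t)$ are therefore \emph{associated}: nondecreasing functions of them have nonnegative covariance.

\subsection{Characteristics}
Let $\rho_0:\R\to[0,1]$ be measurable and set $f(x)=\int_0^x(1-2\rho_0)$. For a large real parameter $N$ we consider deterministic initial conditions, depending on $N$, such that
\begin{equation}\label{eqIC}
\lim_{N\to\infty}N^{-1/3}\max_{|x|\leq MN}|h(x,0)-Nf(x/N)|=0\quad\textrm{for every }M>0.
\end{equation}
Any $\rho_0$ admits such initial conditions, even with a bounded error. Define
\begin{equation}\label{eqQL}
Q(x,t)=\frac t2+\frac{x^2}{2t},\qquad L_v(x,t)=vx+\frac{1-v^2}{2}\,t=Q(x,t)-\frac{(x-vt)^2}{2t}.
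\end{equation}
The hydrodynamic limit of the height at $b=(x,t)$ is given by the Hopf--Lax formula
\begin{equation}
\bar h(b)=\min_{y\in\R}\,[f(y)+Q(x-y,t)].
\end{equation}
Let $y(b)$ be the smallest minimizer. It is nondecreasing in $x$, and $|x-y(b)|\leq t$. The \emph{characteristic} ending at $b$ is
\begin{equation}
\gamma_b(r)=y(b)+r\,v(b),\quad 0\leq r\leq t,\qquad v(b)=\frac{x-y(b)}{t}\in[-1,1].
\end{equation}
For almost every $x$, the density at $b$ is $(1-v(b))/2$.

We recall three standard facts. For $0<r<t$, the characteristic ending at $(\gamma_b(r),r)$ is the restriction of $\gamma_b$. The function $\bar h-L_{v(b)}$ is constant along $\gamma_b$. Finally, for $0\leq s<t$ we have $\bar h(b)=\min_y[\bar h(y,s)+Q(x-y,t-s)]$, where $\bar h(\cdot,0)=f$, and the minimum is attained at $\gamma_b(s)$.

For each $t$, the derivative $\partial_xy(b)\in[0,\infty)$ exists for almost every $x$. There we set
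\begin{equation}\label{eqKappa}
\kappa(b)=\frac1t\Big(\frac1{\partial_xy(b)}-1\Big)\in(-1/t,\infty].
\end{equation}
For smooth $f$ this equals $f''(y(b))$. Inside a fan issuing from a corner of $f$ it equals $\infty$.

\subsection{Scaling limits}
For a bounded measurable function $\psi$ with compact support, let
\begin{equation}
\mathcal H_N(\psi,t)=N^{-1/6}\int_\R\psi(x)\big(h(Nx,Nt)-\E\,h(Nx,Nt)\big)\,\dx x.
\end{equation}
If $\varphi$ is Lipschitz with compact support, summation by parts gives
\begin{equation}\label{eqDensity}
N^{-1/6}\sum_{x\in\Z}\varphi(x/N)\big(\eta_{Nt}(x)-\E\,\eta_{Nt}(x)\big)=\tfrac12\,\mathcal H_N(\varphi',t).
\end{equation}
The limit involves the integrated covariance $\mathcal C_\kappa(t,t')$ of the KPZ fixed point, which is defined in Section~\ref{SectLimit}.

\begin{thm}[Convergence to a Gaussian field]\label{ThmMain}
Assume (\ref{eqIC}). As $N\to\infty$, the field $\mathcal H_N(\psi,t)$, $t>0$, converges in the sense of finite dimensional distributions to a centered Gaussian field $\mathcal H$. The covariances converge as well. For $t'\leq t$ and with $b=(x,t)$,
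\begin{multline}\label{eqLimitCov}
\Cov\big(\mathcal H(\psi,t),\mathcal H(\tilde\psi,t')\big)\\
=2^{-1/3}\int_{\{x:|v(b)|<1\}}\psi(x)\,\tilde\psi(\gamma_b(t'))\,\big(1-v(b)^2\big)^{5/3}\,\mathcal C_{\kappa(b)}(t,t')\,\dx x,
\end{multline}
and this integral converges absolutely.
\end{thm}
The proof is given in Section~\ref{SectAsympt}. Since $\mathcal C_\kappa(t,t)>0$, the limit is nondegenerate wherever the density lies in $(0,1)$. Different characteristics carry independent noises, and shocks give no contribution of their own.

Two special cases involve the Airy$_1$ and Airy$_2$ processes $\mathcal A_1,\mathcal A_2$. We set
\begin{equation}
c_i=\int_\R\Cov\big(\mathcal A_i(0),\mathcal A_i(w)\big)\,\dx w,\qquad i=1,2.
\end{equation}
We do not know these two constants in closed form.

\subsubsection*{Flat initial conditions}
If $\rho_0\equiv\rho\in(0,1)$, for instance for a periodic configuration, then $\kappa=0$ and $\mathcal C_0(t,t)=(2t)^{4/3}c_1$. Hence (\ref{eqDensity}) is asymptotically normal with variance
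\begin{equation}
\tfrac12\,c_1\,\big(4\rho(1-\rho)\big)^{5/3}\,t^{4/3}\int_\R\varphi'(x)^2\,\dx x.
\end{equation}

\subsubsection*{Step initial condition}
For $h(x,0)=|x|$, let $A_t=\frac12\sum_x(h(x,t)-|x|)$. This is the total displacement of all particles. It is also the number of boxes of the Young diagram in the corner growth model.

\begin{cor}\label{CorArea}
As $t\to\infty$, $t^{-7/6}(A_t-\E A_t)$ converges in distribution to a centered normal variable with variance $\sigma^2$, and $t^{-7/3}\Var A_t\to\sigma^2$, where
\begin{equation}
\sigma^2=2^{-7/3}\,\frac{\sqrt\pi\,\Gamma(8/3)}{\Gamma(19/6)}\,c_2.
\end{equation}
\end{cor}

\subsection{Limit processes}\label{SectLimit}
Let $\mathcal L(y,s;w,t)$ be the directed landscape~\cite{DOV22}.
\begin{defin}
For $\kappa>-1/t$, the KPZ fixed point with parabolic initial data is
\begin{equation}
\fh^\kappa(w,t)=\max_{y\in\R}\,[\mathcal L(y,0;w,t)-\kappa y^2],\qquad\fh^\infty(w,t)=\mathcal L(0,0;w,t).
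\end{equation}
For $t'\leq t$ we set
\begin{equation}
\mathcal C_\kappa(t,t')=\int_\R\Cov\big(\fh^\kappa(0,t),\fh^\kappa(w,t')\big)\,\dx w.
\end{equation}
\end{defin}
As processes in $w$, we have $\fh^\infty(w,1)=\mathcal A_2(w)-w^2$ and $\fh^0(w,t)=(2t)^{1/3}\mathcal A_1((2t)^{-2/3}w)$ in law, see~\cite{MQR21}. The integrand in $\mathcal C_\kappa$ is nonnegative, being a limit of covariances of heights. For $t'=t$ it is continuous, and it is positive at $w=0$ because $\fh^\kappa(0,t)\geq\mathcal L(0,0;0,t)$ is not constant.

We will use the following theorem of Aggarwal, Corwin and Hegde, rewritten in our normalization. For $|v|<1$ let
\begin{equation}
\alpha=2^{-1/3}(1-v^2)^{2/3},\qquad\beta=2^{1/3}(1-v^2)^{1/3}.
\end{equation}
Note that $\beta^2=2\alpha$ and $\alpha^2\beta=2^{-1/3}(1-v^2)^{5/3}$.

\begin{thm}[\cite{ACH24a}]\label{ThmACH}
Fix $|v|<1$. Jointly for finitely many $r>0$, the functions
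\begin{equation}
(w,u)\mapsto\frac{H(wN^{2/3},0;vNr+uN^{2/3},Nr)-L_v(vNr+(u-w)N^{2/3},Nr)}{N^{1/3}}
\end{equation}
converge in distribution to $-\alpha\mathcal L(w/\beta,0;u/\beta,r)$, in the topology of uniform convergence on compact sets.
\end{thm}

\section{Finite time estimates}\label{SectFinite}
Throughout, $\|\cdot\|_k$ is the $L^k$ norm. Bounds on it hold for every $k\geq1$, with constants $C,c>0$ that may depend on $k$ and $q$. The maximum of $n$ variables of norm at most $1$ has norm at most $n^{1/k}$. As $k$ is arbitrary, such a maximum costs only an arbitrarily small power of $n$. We use this repeatedly.

\subsection{Estimates for the step initial condition}
\begin{prop}\label{PropOnePoint}
Let $t>0$, $x,y\in\R$ and $n_0=(t-|x-y|)_+^2/(4t)$. Then
\begin{equation}
\big\|H(y,0;x,t)-|x-y|-2n_0\big\|_k\leq C(1+n_0)^{1/3}.
\end{equation}
\end{prop}
\begin{proof}[Proof of Proposition~\ref{PropOnePoint}]
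We may assume that $y=0$ and that $x$ is a nonnegative integer. Then $H=x+2\mathcal N$, where $\mathcal N$ is the number of particles to the right of $x$.

Let $\lambda_{n,n'}$ be the largest point of the $n$-point Laguerre unitary ensemble with weight $z^{n'-n}\exp(-z)$, and put $\tau=q/p$. By~\cite[Theorems 3.7 and 10.2]{BO17} there is a random set $Z\subset\Z_{\geq0}$ such that, for $\zeta>0$ and $n\geq1$,
\begin{equation}\label{eqBO}
\E\prod_{i\geq0}\frac1{1+\zeta\tau^{\mathcal N+i}}=\E\prod_{z\in Z}\frac1{1+\zeta\tau^z},\qquad\Pb(\min Z\geq n)=\Pb(\lambda_{n,n+x}\leq t).
\end{equation}
For $q=0$ the first identity is replaced by the equality in law of $\mathcal N$ and $\min Z$, see~\cite{Jo00}.

For $q>0$, the functions $\prod_{i\geq0}(1+\tau^{r+i})^{-1}$ and $(1+\tau^r)^{-1}$ of $r\in\R$ are the distribution functions of two variables $\chi$ and $\chi_1$ with exponential tails. We take these variables independent of everything else. Since $\{\min Z\}\subset Z\subset\min Z+\Z_{\geq0}$, (\ref{eqBO}) shows that $\mathcal N-\chi$ lies stochastically between $\min Z-\chi$ and $\min Z-\chi_1$. So it suffices to bound $\|\min Z-n_0\|_k$.

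Put $n'=n+x$ and $\mu(n)=(\sqrt n+\sqrt{n'})^2$. By~\cite[Theorem 2]{LR10}, for $0<\vartheta\leq\sqrt{n/n'}$,
\begin{equation}\label{eqLR}
\begin{aligned}
\Pb\big(\lambda_{n,n'}\geq(1+\vartheta)\mu(n)\big)&\leq C\exp\big(-c\,\vartheta^{3/2}n^{1/4}n'^{3/4}\big),\\
\Pb\big(\lambda_{n,n'}\leq(1-\vartheta)\mu(n)\big)&\leq C\exp\big(-c\,\vartheta^{3}n^{1/2}n'^{3/2}\big).
\end{aligned}
\end{equation}
As a function of real $n$, $\mu$ satisfies $\mu(n_0)=\max\{t,x\}$ and $\frac{\dx}{\dx n}\log\mu=1/\sqrt{nn'}$. For $d>0$ set $\vartheta=d/(2\sqrt{nn'})$.

If $n=n_0+d$, then $t\leq(1-\vartheta)\mu(n)$, and hence $\Pb(\min Z\geq n)\leq C\exp(-cd^3/n)$. If $n=n_0-d$ with $d\leq n_0/2$, then $t\geq(1+\vartheta)\mu(n)$, and hence $\Pb(\min Z<n)\leq C\exp(-cd^{3/2}/n^{1/2})$. Together with $\min Z\geq0$, these bounds give $\|\min Z-n_0\|_k\leq C(1+n_0)^{1/3}$.
\end{proof}

For $|v|\leq1$ and $y=0$ we have $L_v(x,t)\leq|x|+2n_0\leq Q(x,t)$, and the second inequality is an equality when $|x|\leq t$. By (\ref{eqQL}) it follows that, for $r\geq1$ and $|x-vr|=O(r^{2/3})$,
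\begin{equation}\label{eqLin}
\big\|H(a;a+(x,r))-L_v(x,r)\big\|_k\leq Cr^{1/3}.
\end{equation}
For $|x-y|\leq t-s$ we write
\begin{equation}
D(y,s;x,t)=H(y,s;x,t)-Q(x-y,t-s).
\end{equation}

The next two lemmas make these bounds uniform over regions. The arguments are of the kind used for last passage percolation in~\cite{BSS14}.

\begin{lem}\label{LemChain}
Let $a$ be a space-time point, $|v|\leq1$, $n\geq1$, and let $\mathcal P=\{(x,r):0\leq r\leq n,\ |x-vr|\leq3+r^{2/3}\}$. Then the variables
\begin{equation}
\Xi^+(a)=\sup_{e\in\mathcal P}\,[H(a;a+e)-L_v(e)],\qquad\Xi^-(a)=\sup_{e\in\mathcal P}\,[H(a-e;a)-L_v(e)]
\end{equation}
satisfy $\|\Xi^\pm(a)\|_k\leq Cn^{1/3}$.
\end{lem}
\begin{proof}[Proof of Lemma~\ref{LemChain}]
Both variables are nonnegative. We join $0$ to a given $e=(vr+w,r)\in\mathcal P$ by a chain $0=e_J,e_{J-1},\ldots,e_0,e$.

If $r<1$, take $J=0$. Otherwise let $2^J\leq r<2^{J+1}$. For $j<J$ put $e_j=(vr_j+w_j,r_j)$, where $r_j=2^j(\lfloor r/2^j\rfloor-1)$ and $w_j$ is a multiple of $2^{2j/3}$ nearest to $w$.

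The step from $e_{j+1}$ to $e_j$ has duration $2^j$ or $2^{j+1}$, and it deviates from the slope $v$ by $O(2^{2j/3})$. As $e$ varies, at most $C(n/2^j)^{5/3}$ different such steps occur. By (\ref{eqLin}), the maximum of $|H-L_v|$ over them has norm at most $C2^{j/3}(n/2^j)^{5/(3k)}$. For $k\geq6$ the sum of these bounds over $j$ is at most $Cn^{1/3}$.

The last step has bounded length and duration. On it, $H$ is at most a constant plus twice the number of rings at one site during that step. This is bounded by a maximum of $O(n^{5/3})$ Poisson variables with bounded means.

Since $L_v$ is linear, (\ref{eqSub}) gives the bound on $\Xi^+$. The reversed chain gives the bound on $\Xi^-$.
\end{proof}

\begin{lem}\label{LemBlock}
Let $t,M\geq1$, and let $B,B'$ be intervals of length at most $Mt^{2/3}$. For every $\delta'>0$,
\begin{equation}
\Big\|\sup_{y\in B,\,x\in B',\,|x-y|\leq t}|D(y,0;x,t)|\Big\|_k\leq C_{\delta'}M^{\delta'}t^{1/3}.
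\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma~\ref{LemBlock}]
After subdividing into $O(M^2)$ pairs of intervals, we may assume that the lengths are at most $(t/2)^{2/3}$. Fix one admissible pair $(y_0,x_0)$ and let $v=(x_0-y_0)/t$. Let $a^-,a^0,a^+$ be the points at times $-t,t/2,2t$ on the line through $(y_0,0)$ and $(x_0,t)$.

Apply (\ref{eqSub}) and Lemma~\ref{LemChain} with $n=t$. For all $y\in B$ and $x\in B'$, the quantity $H(y,0;x,t)-L_v(x-y,t)$ is at most $\Xi^-(a^0)+\Xi^+(a^0)$. It is at least
\begin{equation}
H(a^-;a^+)-L_v(a^+-a^-)-\Xi^+(a^-)-\Xi^-(a^+).
\end{equation}
Moreover, $0\leq(Q-L_v)(x-y,t)\leq Ct^{1/3}$. The claim now follows from (\ref{eqLin}).
\end{proof}

\subsection{Estimates for general initial conditions}
For $q=0$ the dynamics commutes with taking minima of height functions, which leads to the variational formula of~\cite{Se99}. For $q>0$ this holds approximately. The proof compares second class particles with a blocking measure~\cite{Li76}, a device used in~\cite{BS09,QS23}.

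\begin{lem}\label{LemMin}
Let $h',h''$ be initial height functions such that $h'-h''$ is nondecreasing and takes even values. Let $g$ be the process started from $\min\{h',h''\}$. Then for all $(x,t)$ and $n\geq0$,
\begin{equation}
\Pb\big((h'-g)(x,t)\,(h''-g)(x,t)\geq n\big)\leq C\exp(-cn).
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma~\ref{LemMin}]
The heights at $(x,t)$ almost surely depend on finitely many initial values. So we may assume that $h'-h''$ is constant outside a finite interval. We may also assume that it changes sign, since otherwise the product vanishes.

Then $g=h'$ far to the left and $g=h''$ far to the right, at all times. The three particle configurations satisfy $\eta'\leq\eta\leq\eta''$, where $\eta$ belongs to $g$.

Read the values of $\eta$, from left to right, at the finitely many sites where $\eta'\neq\eta''$. This gives a word $\xi_t$, and $\xi_0=0\cdots01\cdots1$. Now $(h'-g)(x,t)$ is twice the number of letters $1$ at sites $\leq x$, and $(h''-g)(x,t)$ is twice the number of letters $0$ at sites $>x$. The product is thus at most $4\,\mathrm{inv}(\xi_t)$, where $\mathrm{inv}$ counts the pairs in which a $1$ precedes a $0$.

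The word changes only through rings between two neighboring sites that both carry a letter. Such rings do not affect $(\eta',\eta'')$. Hence, given the trajectory of $(\eta',\eta'')$, the word is a time-inhomogeneous Markov chain. At the available positions it makes the moves $10\to01$ with rate $p$ and $01\to10$ with rate $q$.

The measure $\tau^{\mathrm{inv}(\xi)}$, $\tau=q/p$, is invariant for this chain and dominates the initial law. Therefore $\Pb(\xi_t=\xi)\leq\tau^{\mathrm{inv}(\xi)}$. The number of words with $j$ inversions is at most the number of partitions of $j$, which grows subexponentially. The claim follows by summing over $j\geq n/4$.
\end{proof}

\begin{prop}\label{PropVar}
Uniformly over initial height functions, $x\in\R$ and $t\geq1$,
\begin{equation}
\Big\|h(x,t)-\min_{y\in\Z,\,|y-x|\leq t}\,[h(y,0)+H(y,0;x,t)]\Big\|_k\leq C\log^2(2+t).
\end{equation}
\end{prop}
\begin{proof}[Proof of Proposition~\ref{PropVar}]
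By (\ref{eqSub}), only a lower bound on $h(x,t)$ is needed. For a finite interval $I\subset\Z$, let $h^I$ be the process started from $\min_{y\in I}[h(y,0)+|\cdot-y|]$. This function agrees with $h(\cdot,0)$ on $I$.

Take $I=\Z\cap[x-Mt,x+Mt]$ with a large constant $M$. Then $h^I(x,t)=h(x,t)$ unless a chain of successive rings joins the complement of $I$ to $x$. This has probability at most $C\exp(-t)$. The difference is at most four times the number of rings at $x$, so its norm is bounded.

If an interval is the union of two adjacent intervals $I'$ and $I''$, Lemma~\ref{LemMin} applies to $h^{I'}$ and $h^{I''}$. It shows that $\min\{h^{I'},h^{I''}\}-h^{I'\cup I''}$ at $(x,t)$ has uniformly exponential tails.

Bisect $I$ repeatedly until single sites remain. There are $O(\log(2+t))$ generations. The largest of the $O(t)$ errors has norm $O(\log(2+t))$. This proves the claim with the minimum taken over all $y\in I$.

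Finally, let $y^+$ be the largest integer with $y^+\leq x+t$. For $y>y^+$,
\begin{equation}
h(y,0)+H(y,0;x,t)\geq h(y,0)+y-\lfloor x\rfloor\geq h(y^+,0)+y^+-\lfloor x\rfloor.
\end{equation}
By Proposition~\ref{PropOnePoint}, $H(y^+,0;x,t)-(y^+-\lfloor x\rfloor)$ has bounded norm. So these $y$ can be discarded, and the same holds on the left.
\end{proof}

\section{Decay of the covariance}\label{SectCov}
From now on we use macroscopic coordinates. We set
\begin{equation}
\e=N^{-1/3},\qquad\delta=1/100,\qquad\sh(b)=N^{-1}h(Nb),
\end{equation}
and we define $\sH$ and $\sD$ from $H$ and $D$ in the same way. In these units the fluctuations are of order $\e^2$ and the correlation length is $\e$.

The observation points $b=(x,t)$ have $t$ in a fixed finite set $\mathcal T\subset(0,\infty)$ and $x$ in a fixed bounded interval. Constants may depend on both. We take $N$ large, so that by (\ref{eqIC}) we have $|\sh(\cdot,0)-f|\leq\e^2$ wherever this is needed.

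The spreading of the characteristics near $b$ is measured by
\begin{equation}
\Lambda(b)=1+\sup_{x_1\neq x}\frac{y(x_1,t)-y(x,t)}{x_1-x}.
\end{equation}
For $0\leq s\leq t$ and $x_1\neq x$ we have
\begin{equation}\label{eqSpread}
\frac st\leq\frac{\gamma_{(x_1,t)}(s)-\gamma_b(s)}{x_1-x}\leq\Lambda(b).
\end{equation}
We call $b$ \emph{regular} if
\begin{equation}
1-|v(b)|\geq\Lambda(b)^{1/2}N^{-3/10}.
\end{equation}
For $0\leq s<t$, the cost of reaching $b$ through $(y,s)$ is
\begin{equation}
W_{b,s}(y)=\bar h(y,s)+Q(x-y,t-s)-\bar h(b)\geq0.
\end{equation}

\begin{thm}\label{ThmCov}
Let $b=(x,t)$ and $b'=(x',t')$ be regular, with $t'\leq t$. Put $\lambda=\max\{\Lambda(b),\Lambda(b')\}$ and $u=|x'-\gamma_b(t')|/\e$. Then
\begin{equation}
0\leq\Cov\big(\sh(b),\sh(b')\big)\leq C\,\e^4\,\lambda^{9/10}\,(1+u)^{-6/5}.
\end{equation}
\end{thm}
\begin{proof}[Proof of Theorem~\ref{ThmCov}]
We use Lemmas~\ref{LemGeo}--\ref{LemCut}, which are stated and proved in Section~\ref{SectLemmas}. The lower bound follows from association.

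By Lemma~\ref{LemFluct} and the Cauchy--Schwarz inequality, the covariance is at most $C\e^4\lambda^{2\delta}$. This suffices if $u\leq u_0\lambda^{2/3}$, for any constant $u_0$. So let $u>u_0\lambda^{2/3}$ with $u_0$ large. By symmetry we may assume that $d=x'-\gamma_b(t')=\e u$ is positive.

\emph{Step 1: a separating characteristic.} By Lemma~\ref{LemGeo}(c) there is a point $m$ in the middle third of $[\gamma_b(t'),x']$ with $\Lambda(m,t')\leq C\lambda$. Let $\ell=\gamma_{(m,t')}$, and let $v$ be its slope. Set
\begin{equation}
s=u^{-15/8}.
\end{equation}
Since $u_0\leq u\leq CN^{1/3}$, we have $N^{-2/3}\leq s\leq t'/2$. We claim that $c\,\e^2u^{1/8}$ is a lower bound for
\begin{equation}\label{eqLoss}
\begin{aligned}
&W_{b,s}(y)&&\textrm{ if }y\geq\ell(s),\\
&W_{b',s}(y)&&\textrm{ if }y\leq\ell(s),\\
&W_{b,t'}(y)&&\textrm{ if }t'<t\textrm{ and }y\geq m-d/12.
\end{aligned}
\end{equation}

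Note that $sd^2=\e^2u^{1/8}$ and $d^2/\lambda\geq\e^2u^{1/2}$. The third bound follows from Lemma~\ref{LemGeo}(a). The second follows from Lemma~\ref{LemGeo}(b), and so does the first when $t'=t$.

For the first bound with $t'<t$, let $w$ be the position at time $t'$ of the segment from $(y,s)$ to $b$. Then
\begin{equation}
W_{b,s}(y)=W_{(w,t'),s}(y)+W_{b,t'}(w).
\end{equation}
If $w\geq m-d/12$, we apply the third bound to the last term. Otherwise we apply Lemma~\ref{LemGeo}(b) to the first term. This proves the claim.

We can thus choose $\Delta\in2N^{-1}\Z$ of order $\e^2u^{1/8}$ such that $\e^2\leq\Delta\leq N^{-5/8}$ and all quantities in (\ref{eqLoss}) are at least $10\Delta$. Then $\lambda^\delta\e^2/\Delta\leq Cu^{-1/10}$.

We say that an event is \emph{likely} if its complement has probability at most $C_ku^{-k}$ for every $k$. By Markov's inequality, a variable with all norms $O(\lambda^\delta\e^2)$ is likely to be smaller than $\Delta/2$.

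Split the rings at positive times into three independent families. The family $\omega_0$ consists of those up to time $s$. The family $\omega_+$ consists of those at points $(y,r)$ with $s<r\leq t'$ and $y>\ell(r)$. The remaining rings form $\omega_-$.

\emph{Step 2: $\sh(b)$ is insensitive to $\omega_+$.} Let $\tilde\sh$ be the process obtained by resampling $\omega_+$. We show that the event $\tilde\sh(b)\geq\sh(b)$ is likely.

Apply Lemma~\ref{LemCut} to $\sh$ at time $s$, with $z$ the smallest point of $N^{-1}\Z$ such that $z\geq\ell(s)$. It yields a process $\sg\leq\sh$, run with the original clocks, for which $\sg(b)=\sh(b)$ is likely. At $a=(\ell(s),s)$ we have $\sg(a)\leq\sh(a)-\Delta+2/N$. By (\ref{eqSub}) we also have $\sh(a)\leq\bar h(a)+\e^2+|\sD(\ell(0),0;a)|$.

Let $a^+=(m,t')$, and let $e$ range over the strip $\{(y,r):s\leq r\leq t',\ |y-\ell(r)|\leq3/N\}$. We use (\ref{eqSub}), Proposition~\ref{PropOnePoint} and Lemma~\ref{LemChain}, together with Lemma~\ref{LemFluct} for $\tilde\sh(a^+)$. They give
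\begin{equation}
\begin{aligned}
\sg(e)&\leq\sg(a)+\sH(a;e)\leq\bar h(a)+L_v(e-a)-\Delta+R_1,\\
\tilde\sh(e)&\geq\tilde\sh(a^+)-\tilde\sH(e;a^+)\geq\bar h(a^+)-L_v(a^+-e)-R_2.
\end{aligned}
\end{equation}
Here $R_1,R_2$ do not depend on $e$ and satisfy $\|R_i\|_k\leq C\lambda^\delta\e^2$. Since $\bar h(a^+)-\bar h(a)=L_v(a^+-a)$, it is likely that $\sg\leq\tilde\sh$ on the whole strip.

On this event, $\sg\leq\tilde\sh$ also holds everywhere to the left of the strip, up to time $t'$. Indeed, it holds at time $s$, and to the left of the strip both processes use the same clocks. So by monotonicity of (\ref{eqUpdate}) no first violation can occur there. (Sites without rings exist arbitrarily far to the left, which reduces this to a finite system.)

If $t'=t$, we conclude that $\tilde\sh(b)\geq\sg(b)=\sh(b)$ is likely.

If $t'<t$, apply Lemma~\ref{LemCut} once more, now to $\tilde\sh$ at time $t'$, with $z$ the smallest point of $N^{-1}\Z$ such that $z\geq m$. At time $t'$, the resulting process $\tilde\sh'$ is the largest height function that agrees with $\tilde\sh$ on $(-\infty,z]$. On the above event it therefore dominates $\sg$. After time $t'$ all clocks agree. So it is likely that $\tilde\sh(b)=\tilde\sh'(b)\geq\sg(b)=\sh(b)$.

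The pair $(\sh(b),\tilde\sh(b))$ is exchangeable, so the equality $\sh(b)=\tilde\sh(b)$ is likely. By H\"older's inequality and Lemma~\ref{LemFluct},
\begin{equation}\label{eqInsens}
\|\sh(b)-\tilde\sh(b)\|_2\leq C\lambda^\delta\e^2u^{-2}.
\end{equation}
The mirror image of the argument for $t'=t$ gives the same bound for $\sh(b')$ when $\omega_-$ is resampled.

\emph{Step 3: conclusion.} Write $F=\sh(b)$ and $G=\sh(b')$. Set $\hat F=\E[F|\omega_0,\omega_-]$ and $\hat G=\E[G|\omega_0,\omega_+]$. Then $\|F-\hat F\|_2$ and $\|G-\hat G\|_2$ are bounded by the right-hand side of (\ref{eqInsens}). Given $\omega_0$, the variables $\hat F$ and $\hat G$ are independent. Hence
\begin{equation}
\Cov(F,G)\leq\Cov\big(\E[F|\omega_0],\E[G|\omega_0]\big)+C\lambda^{2\delta}\e^4u^{-2}.
\end{equation}
The standard deviation of $\E[F|\omega_0]$ is at most the $L^2$ norm of the change in $F$ when $\omega_0$ is resampled, and likewise for $G$. By (\ref{eqEarly}), the first term is thus at most $C\lambda^{2\delta}\e^4s^{2/3-2\delta}$. Since $\frac{15}8(\frac23-2\delta)>\frac65$, the theorem is proved.
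\end{proof}

\subsection{Some lemmas}\label{SectLemmas}
The first lemma is deterministic.

\begin{lem}\label{LemGeo}
Let $b=(x,t)$ and $0\leq s<t$.
\begin{itemize}
\item[(a)] $W_{b,s}(y)\geq(y-\gamma_b(s))^2/(4t\Lambda(b))$ for all $y$.
\item[(b)] If $d>0$, and either $y\geq\gamma_{(x+d,t)}(s)$ or $y\leq\gamma_{(x-d,t)}(s)$, then $W_{b,s}(y)\geq sd^2/(4t^2)$.
\item[(c)] $\Lambda(\cdot,t)^a$ is locally integrable for every $a<1$. Moreover, every interval of length $d/3$ contained in $[x-d,x+d]$ contains a point $m$ with $\Lambda(m,t)\leq C\Lambda(b)$.
\end{itemize}
\end{lem}
\begin{proof}[Proof of Lemma~\ref{LemGeo}]
For any $x_1$, put $z_1=\gamma_{(x_1,t)}(s)$. The Hopf--Lax formula gives
\begin{equation}
\begin{aligned}
\bar h(y,s)&\geq\bar h(x_1,t)-Q(x_1-y,t-s),\\
\bar h(b)&\leq\bar h(x_1,t)-Q(x_1-z_1,t-s)+Q(x-z_1,t-s).
\end{aligned}
\end{equation}
Consequently
\begin{equation}
W_{b,s}(y)\geq\frac{(x_1-x)(y-z_1)}{t-s}.
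\end{equation}
For (a), take $x_1=x+(y-\gamma_b(s))/(2\Lambda(b))$ and use the upper bound in (\ref{eqSpread}). For (b), take $x_1=x\pm d/2$ and use the lower bound.

For (c), note that $\Lambda-1$ is bounded by the maximal function of the measure $\dx y(\cdot,t)$. Points with $|x_1-x|\geq1$ contribute at most $1+2t$ to it. So the weak type inequality gives the integrability.

Next let $|m-x|\leq d$. If $|x_1-m|\geq d$, then $|y(x_1,t)-y(m,t)|\leq3\Lambda(b)|x_1-m|$. The other points $x_1$ involve only the restriction of the measure to $(x-2d,x+2d)$, which has mass at most $4\Lambda(b)d$. By the weak type inequality, the set of such $m$ with $\Lambda(m,t)>C\Lambda(b)$ has measure less than $d/3$ if $C$ is large.
\end{proof}

Let $\mathcal Z_b(s)=\{y\in N^{-1}\Z:|y-x|\leq t-s\}$. We call a time $s$ \emph{admissible} for $b$ if $N^{-2/3}\leq s\leq t/2$, or if $s\in\mathcal T$ and $s<t$.

\begin{lem}\label{LemFluct}
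Let $\Lambda=\Lambda(b)<\infty$ and let $s$ be admissible. There is a random variable $R$ with $\|R\|_k\leq C\Lambda^\delta\e^2$ such that $|\sh(b)-\bar h(b)|\leq R$ and
\begin{equation}\label{eqTwoStep}
\sh(y,s)+\sH(y,s;b)\geq\bar h(b)+\tfrac12W_{b,s}(y)-R\quad\textrm{for all }y\in\mathcal Z_b(s).
\end{equation}
If $\sh^0$ is obtained by resampling the clocks up to time $s$, then
\begin{equation}\label{eqEarly}
\|\sh(b)-\sh^0(b)\|_2\leq C\Lambda^\delta\e^2s^{1/3-\delta}.
\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma~\ref{LemFluct}]
For $y\in\mathcal Z_b(s)$ and $y_0\in\mathcal Z_{(y,s)}(0)$, set
\begin{equation}
\begin{aligned}
P(y_0,y)&=\sh(y_0,0)+\sH(y_0,0;y,s)+\sH(y,s;b),\\
W(y_0,y)&=f(y_0)+Q(y-y_0,s)+Q(x-y,t-s)-\bar h(b),\\
w(y_0,y)&=1+\e^{-1}\max\{|y_0-\gamma_b(0)|,|y-\gamma_b(s)|\}.
\end{aligned}
\end{equation}
We have $W\geq\max\{W_{b,0}(y_0),W_{b,s}(y)\}$. So Lemma~\ref{LemGeo}(a) gives
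\begin{equation}\label{eqw}
w^2\leq C\Lambda(1+W/\e^2).
\end{equation}

Let $V=\min P$. Apply Proposition~\ref{PropVar} between the times $s$ and $t$, and also between the times $0$ and $s$ at each of the $O(N)$ points $y$. We obtain a variable $\mathcal E$ with $\|\mathcal E\|_k\leq CN^{-8/9}\leq C\e^2s^{1/3}$ such that
\begin{equation}\label{eqE}
|\sh(b)-V|\leq\mathcal E,\qquad\sh(y,s)+\sH(y,s;b)\geq\min_{y_0}P(y_0,y)-\mathcal E.
\end{equation}

Next define
\begin{equation}
Y_1=\max\frac{|\sD(y_0,0;y,s)|}{\e^2w^\delta},\qquad Y_2=\max\frac{|\sD(y,s;b)|}{\e^2w^\delta}.
\end{equation}
Use Lemma~\ref{LemBlock} with $\delta'=\delta/2$ on each range $2^j\leq w<2^{j+1}$. For $Y_1$ this means $M=C2^js^{-2/3}$. Summing over $j$ gives $\|Y_1\|_k\leq Cs^{1/3-\delta}$ and $\|Y_2\|_k\leq C$.

With $Y=1+Y_1+Y_2$, (\ref{eqw}) implies
\begin{equation}\label{eqPW}
|P-\bar h(b)-W|\leq\e^2Yw^\delta\leq\tfrac12W+R_0,\qquad R_0=C\Lambda^\delta Y^2\e^2.
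\end{equation}
By (\ref{eqSub}) we also have $\sh(b)\leq\bar h(b)+\e^2+|\sD(y(b),0;b)|$. Together with (\ref{eqE}) and (\ref{eqPW}), this proves the first two claims with
\begin{equation}
R=R_0+\mathcal E+\e^2+|\sD(y(b),0;b)|.
\end{equation}

The same inequalities show that $W\leq2R$ at any minimizer of $P$. Hence $w^2\leq C\Lambda R/\e^2$ there. Resampling changes only the middle term of $P$. Marking the resampled quantities by the superscript $0$, we get
\begin{equation}
|V-V^0|\leq C\e^2(Y_1+Y_1^0)\big(\Lambda(R+R^0)/\e^2\big)^{\delta/2}.
\end{equation}
Now (\ref{eqEarly}) follows from H\"older's inequality and (\ref{eqE}).
\end{proof}

The logarithmic error in Proposition~\ref{PropVar} would be too large for (\ref{eqInsens}) at macroscopic distances. The next lemma gives an exact equality instead.

\begin{lem}\label{LemCut}
Let $b$ be regular and $s$ admissible. Let $z\in N^{-1}\Z$ and $\Delta\in2N^{-1}\Z$ satisfy $\e^2\leq\Delta\leq N^{-5/8}$ and $W_{b,s}\geq10\Delta$ on $[z,\infty)$. Start three processes at time $s$ from
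\begin{equation}
\sh'(y,s)=\sh(y\wedge z,s)+(y-z)_+,\qquad\sh''(y,s)=\sh(y\vee z,s)+(z-y)_+-\Delta,
\end{equation}
and $\sg(\cdot,s)=\min\{\sh'(\cdot,s),\sh''(\cdot,s)\}$. Then $\sg\leq\sh\leq\sh'$, and
\begin{equation}
\Pb\big(\sg(b)\neq\sh'(b)\big)\leq C\big(\Lambda(b)^\delta\e^2/\Delta\big)^k.
\end{equation}
The mirror image of this statement holds as well.
\end{lem}
\begin{proofOFdummy}\end{proofOFdummy}
\begin{proof}[Proof of Lemma~\ref{LemCut}]
The ordering holds at time $s$, and hence at all later times.

Let $y^+=\max\mathcal Z_b(s)$ and $\hat z=\min\{z,y^+\}$. Since $z>\gamma_b(s)$, we have $\hat z\in\mathcal Z_b(s)$. By regularity, $y^+-\gamma_b(s)\geq c\Lambda(b)^{1/2}N^{-3/10}$. Lemma~\ref{LemGeo}(a) then gives $W_{b,s}(y^+)\geq cN^{-3/5}\geq10\Delta$. Thus $W_{b,s}\geq10\Delta$ on $[\hat z,y^+]$.

For lattice points $y\leq\hat z$, monotonicity gives
\begin{equation}
\sh''(y,s)+\Delta+\sH(y,s;b)\geq\sh(\hat z,s)+\hat z-y+\sH(y,s;b)\geq\sh(\hat z,s)+\sH(\hat z,s;b).
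\end{equation}
For $\hat z<y\leq y^+$ we have $\sh''(y,s)+\Delta=\sh(y,s)$. So Proposition~\ref{PropVar}, applied to $\sh''$, and (\ref{eqTwoStep}) give
\begin{equation}
\sh''(b)\geq\bar h(b)+4\Delta-R-\mathcal E',\qquad\|\mathcal E'\|_k\leq C\e^2.
\end{equation}
Also $\sg(b)\leq\sh(b)\leq\bar h(b)+R$.

On the event $\{R\leq\Delta,\ \mathcal E'\leq\Delta\}$ we therefore have $\sh''(b)-\sg(b)\geq\Delta$. If in addition $\sg(b)\neq\sh'(b)$, then $N^2(\sh'-\sg)(b)\,(\sh''-\sg)(b)\geq N\Delta$. The difference $\sh'-\sh''$ is nondecreasing at time $s$. So by Lemma~\ref{LemMin} this has probability at most $C\exp(-cN\Delta)$. Markov's inequality for $R$ and $\mathcal E'$ completes the proof.
\end{proof}

Points that are not regular have small fluctuations.

\begin{lem}\label{LemIrregular}
If $b$ is not regular and $\Lambda=\Lambda(b)<\infty$, then
\begin{equation}
\|\sh(b)-\E\,\sh(b)\|_2\leq C\Lambda^{1/3}\e^2N^{-2/11}.
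\end{equation}
\end{lem}
\begin{proof}[Proof of Lemma~\ref{LemIrregular}]
Let $V$ and $V_0$ be the minima over $y\in\mathcal Z_b(0)$ of $\sh(y,0)+\sH(y,0;b)$ and of $\sh(y,0)+Q(x-y,t)$. Note that $V_0$ is deterministic. By Proposition~\ref{PropVar}, it is enough to bound $\|V-V_0\|_2$.

By Proposition~\ref{PropOnePoint} there is a variable $Y\geq1$ with $\|Y\|_k\leq CN^\delta$ such that
\begin{equation}\label{eqEdge}
|\sD(y,0;b)|\leq Y\big(N^{-1}+\e^2(t-|x-y|)^{2/3}\big)\quad\textrm{for all }y\in\mathcal Z_b(0).
\end{equation}
Both minimized expressions thus differ from $\bar h(b)+W_{b,0}(y)$ by at most $CY\e^2$. So their minimizers satisfy $W_{b,0}(y)\leq CY\e^2$.

By Lemma~\ref{LemGeo}(a), and because $b$ is not regular, these minimizers satisfy
\begin{equation}
t-|x-y|\leq t(1-|v(b)|)+|y-y(b)|\leq C(\Lambda Y)^{1/2}N^{-3/10}.
\end{equation}
Inserting this into (\ref{eqEdge}) gives $|V-V_0|\leq C\Lambda^{1/3}Y^{4/3}\e^2N^{-1/5}$. It remains to note that $\frac15-\frac43\delta>\frac2{11}$.
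\end{proof}

\section{Asymptotic analysis}\label{SectAsympt}
\subsection{General initial conditions}
The proof of Theorem~\ref{ThmMain} combines Theorem~\ref{ThmCov} with the following local limit.

\begin{prop}[Convergence near a characteristic]\label{PropLocal}
Let $b=(x,t)$ be such that $v=v(b)\in(-1,1)$ and $\partial_xy(b)$ exists. Put $\kappa=\kappa(b)$. Then for $u\in\R$ and $0<t'\leq t$,
\begin{equation}
\lim_{N\to\infty}\e^{-4}\Cov\big(\sh(b),\sh(\gamma_b(t')+\e u,t')\big)=\alpha^2\,\Cov\big(\fh^\kappa(0,t),\fh^\kappa(u/\beta,t')\big).
\end{equation}
\end{prop}
\begin{proof}[Proof of Proposition~\ref{PropLocal}]
Write $y_*=y(b)$ and $\theta=\partial_xy(b)$. The hypothesis implies $\Lambda(b)<\infty$. The rescaled initial profile is
\begin{equation}
f_\e(w)=\e^{-2}[f(y_*+\e w)-f(y_*)-v\e w]=\e^{-2}W_{b,0}(y_*+\e w)-\frac{w^2}{2t}.
\end{equation}

We first identify its limit. The function $\Phi(x_1)=\max_y[x_1y/t-y^2/(2t)-f(y)]$ is convex, with subgradient $y(x_1,t)/t$. Hence
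\begin{equation}
\Phi(x+\xi)=\Phi(x)+\frac{\xi y_*}t+\frac{\theta\xi^2}{2t}+o(\xi^2).
\end{equation}
Since $W_{b,0}(y)=f(y)+y^2/(2t)-xy/t+\Phi(x)$, it follows that
\begin{equation}
W_{b,0}(y)\geq\frac{\xi(y-y_*)}{t}-\frac{\theta\xi^2}{2t}+o(\xi^2),
\end{equation}
with equality for $y=y(x+\xi,t)$.

Take $\xi$ to be a fixed multiple of $\e$, let $\e\to0$, and then optimize over the multiple. In view of (\ref{eqKappa}) we obtain two facts:
\begin{itemize}
\item[(i)] $\liminf f_\e(w_\e)\geq\kappa w^2/2$ whenever $w_\e\to w$;
\item[(ii)] for each $w$ with $\kappa w^2<\infty$ there are $w_\e\to w$ with $f_\e(w_\e)\to\kappa w^2/2$.
\end{itemize}
Here $\infty\cdot0=0$.

For $r\in\{t,t'\}$ and fixed $u$, let
\begin{equation}
\begin{aligned}
X_N(u,r)&=\e^{-2}\big[\sh(\gamma_b(r)+\e u,r)-\bar h(\gamma_b(r),r)-v\e u\big],\\
K_N(w)&=\e^{-2}\big[\sH(y_*+\e w,0;\gamma_b(r)+\e u,r)-L_v(vr+\e(u-w),r)\big].
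\end{aligned}
\end{equation}
By Proposition~\ref{PropVar} and (\ref{eqIC}),
\begin{equation}
X_N(u,r)=\min_w\,[f_\e(w)+K_N(w)]+o(1)\quad\textrm{in }L^k.
\end{equation}
The variable $w$ runs over a grid of mesh $\e^2$. This grid eventually covers every bounded interval, because $|v|<1$. Rounding $w$ to the grid changes $f_\e$ by $O(\e)$.

By Lemma~\ref{LemBlock}, summed over dyadic ranges of $w$,
\begin{equation}
\Big|K_N(w)-\frac{(u-w)^2}{2r}\Big|\leq Y_N(1+|w|)^\delta,\qquad\|Y_N\|_k\leq C.
\end{equation}
Together with Lemma~\ref{LemGeo}(a) and $r\leq t$, this gives
\begin{equation}
f_\e(w)+K_N(w)\geq cw^2-C-Y_N(1+|w|)^\delta,
\end{equation}
with constants depending on $b$ and $u$. At the grid point nearest to $0$, the left-hand side is at most $C(1+Y_N)$. Hence the minimizers are tight and $X_N(u,r)$ is bounded in every $L^k$.

Now Theorem~\ref{ThmACH}, the facts (i) and (ii), and the Skorokhod representation theorem show that $X_N(u,r)$ converges in distribution to
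\begin{equation}
\min_w\,\big[\kappa w^2/2-\alpha\mathcal L(w/\beta,0;u/\beta,r)\big]=-\alpha\,\fh^\kappa(u/\beta,r).
\end{equation}
The convergence holds jointly for the two points $(0,t)$ and $(u,t')$. By the moment bounds, the covariances converge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Let $t_1\leq\cdots\leq t_n$, and let $\psi_1,\ldots,\psi_n$ be test functions supported in $[-M,M]$. We have
\begin{equation}
\mathcal H_N(\psi_i,t_i)=\e^{-5/2}\int\psi_i(x)\big(\sh(x,t_i)-\E\,\sh(x,t_i)\big)\,\dx x.
\end{equation}
By Lemmas~\ref{LemIrregular} and~\ref{LemGeo}(c), the points that are not regular contribute $O(N^{1/6-2/11})=o(1)$ in $L^2$. So we may replace $\psi_i$ by its restriction $\psi_i^N$ to the regular points. As $N\to\infty$, $\psi_i^N$ converges boundedly and almost everywhere to the restriction of $\psi_i$ to $\{|v(\cdot,t_i)|<1\}$.

\emph{Step 1: the covariance.} For $j\leq i$ let $\gamma_{ij}(x)=\gamma_{(x,t_i)}(t_j)$. By (\ref{eqSpread}), the image of Lebesgue measure under $\gamma_{ij}$ has a bounded density. The covariance of $\mathcal H_N(\psi_i^N,t_i)$ and $\mathcal H_N(\psi_j^N,t_j)$ equals $\iint G_N^{ij}\,\dx u\,\dx x$, where
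\begin{equation}
G_N^{ij}(x,u)=\psi_i^N(x)\,\psi_j^N(\gamma_{ij}(x)+\e u)\,\e^{-4}\Cov\big(\sh(x,t_i),\sh(\gamma_{ij}(x)+\e u,t_j)\big).
\end{equation}

Let $\nu$ be the finite measure $(1+|u|)^{-6/5}\dx u\,\dx x$ on $[-M,M]\times\R$. By Theorem~\ref{ThmCov} and Lemma~\ref{LemGeo}(c), the functions $(1+|u|)^{6/5}G_N^{ij}$ are bounded in $L^{11/10}(\nu)$. In particular they are uniformly integrable.

Translations are continuous in $L^1$. Hence $\psi_i^N(x)\psi_j^N(\gamma_{ij}(x)+\e u)$ converges in $\nu$-measure to $\psi_i(x)\psi_j(\gamma_{ij}(x))$ on $\{|v(x,t_i)|<1\}$, and to $0$ elsewhere. By Proposition~\ref{PropLocal} and Vitali's theorem, the covariance converges to an absolutely convergent integral. Integrating over $u$ produces the factor $\alpha^2\beta\,\mathcal C_\kappa(t_i,t_j)$. This is (\ref{eqLimitCov}).

\emph{Step 2: decomposition into blocks.} By linearity and the Cram\'er--Wold device, it suffices to prove that $S=\sum_i\mathcal H_N(\psi_i^N,t_i)$ is asymptotically normal. Cut $\R$ into intervals $I_l$ of length $\e\log N$, and write $S=\sum_lS_l$ with
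\begin{equation}
S_l=\e^{-5/2}\sum_{i=1}^n\int_{\{x:\gamma_{i1}(x)\in I_l\}}\psi_i^N(x)\big(\sh(x,t_i)-\E\,\sh(x,t_i)\big)\,\dx x.
\end{equation}
Define $S_l^*$ in the same way with $|\psi_i^N|$ in place of $\psi_i^N$. We claim that
\begin{equation}\label{eqOff}
\sum_{l\neq l'}|\Cov(S_l,S_{l'})|\leq\sum_{l\neq l'}\Cov(S_l^*,S_{l'}^*)\to0.
\end{equation}

The inequality holds because the covariances of heights are nonnegative. The second sum is a finite sum of integrals of $|G_N^{ij}|$. Each is taken over the set where $\gamma_{i1}(x)$ and $\gamma_{j1}(\gamma_{ij}(x)+\e u)$ lie in different intervals $I_l$.

By (\ref{eqSpread}), these two points are at distance at most $\Lambda(\gamma_{ij}(x),t_j)\,\e|u|$, and this value of $\Lambda$ is finite for almost every $x$. For fixed $K$, the set of $x\in[-M,M]$ for which $\gamma_{i1}(x)$ is within $K\e$ of an endpoint of some $I_l$ has measure $O(K/\log N)$. So the $\nu$-measure of the domain of integration tends to $0$. Uniform integrability gives (\ref{eqOff}).

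\emph{Step 3: normality.} We follow~\cite{Ne80}. Suppose that $F^*\pm F$ and $G^*\pm G$ are nondecreasing functions of associated variables. Then $|\Cov(F,G)|\leq\Cov(F^*,G^*)$. Apply this to the real and imaginary parts of $\exp(\mathrm iS_l)$ and $\exp(\mathrm i\sum_{l'>l}S_{l'})$, with $F^*=S_l^*$ and $G^*=\sum_{l'>l}S_{l'}^*$. Telescoping gives
\begin{equation}
\Big|\E\exp(\mathrm iS)-\prod_l\E\exp(\mathrm iS_l)\Big|\leq4\sum_{l<l'}\Cov(S_l^*,S_{l'}^*)\to0.
\end{equation}
So the $S_l$ may be replaced by independent copies. By Step 1 and (\ref{eqOff}), the sum of their variances converges to the limit of $\Var S$.

Each set $\{x:\gamma_{i1}(x)\in I_l\}$ has measure $O(\e\log N)$. By Lemma~\ref{LemFluct} and H\"older's inequality,
\begin{equation}
\sum_l\E S_l^4\leq C\e^{-2}(\e\log N)^3\sum_{i=1}^n\int_{-M}^M\Lambda(x,t_i)^{4\delta}\,\dx x=O(\e\log^3N).
\end{equation}
This is Lyapunov's condition, and the theorem follows.
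\end{proof}

\subsection{Step initial condition}
\begin{proof}[Proof of Corollary~\ref{CorArea}]
Take $N=t$, $f(y)=|y|$, and let $\psi$ be the indicator function of $[-M,M]$ with $M$ large.

For $|x|\geq Mt$, the variable $h(x,t)-|x|$ has bounded $L^4$ norm by Proposition~\ref{PropOnePoint}. It vanishes unless a chain of successive rings joins $0$ to $x$, which has probability at most $\exp(-|x|)$. Therefore
\begin{equation}
t^{-7/6}(A_t-\E A_t)=\tfrac12\mathcal H_N(\psi,1)+o(1)\quad\textrm{in }L^2.
\end{equation}

For $b=(x,1)$ with $|x|<1$ we have $y(b)=0$, $v(b)=x$ and $\kappa(b)=\infty$. For $|x|\geq1$ we have $|v(b)|=1$. Since $\mathcal C_\infty(1,1)=c_2$, Theorem~\ref{ThmMain} gives the result with
\begin{equation}
\sigma^2=\tfrac14\,2^{-1/3}c_2\int_{-1}^1(1-x^2)^{5/3}\,\dx x=2^{-7/3}\,\frac{\sqrt\pi\,\Gamma(8/3)}{\Gamma(19/6)}\,c_2.\qedhere
\end{equation}
\end{proof}

\end{document}
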